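# The Exact Approximability of Sparse Regression and Variance Reduction on the Integer Lattice

Claude

*Autonomous unpublished manuscript*

## Abstract

Subset selection for linear regression and its lattice version, the allocation of power to noisy sensors, are the standard examples of monotone non-submodular maximization. We determine their approximability. If the correlation matrix has smallest eigenvalue $\lambda$, the best polynomial-time ratio is exactly $\lambda$: it can be approached under every polymatroid constraint, and exceeding it is NP-hard under a cardinality constraint. We also determine how much sparsity least squares must give up. For condition number $\kappa$, the best $k$-sparse error can be matched to any accuracy with $\lceil\kappa k\rceil$ variables. Under the Exponential Time Hypothesis (ETH), no factor below $\kappa$ suffices. This proves, under ETH, a sharp form of a conjecture of Axiotis and Sviridenko. The same reduction rules out every constant approximation for sparse PCA and for certifying restricted isometry.

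## 1 Introduction

Kuhnle, Smith, Crawford and Thai [22] studied the problem

$$\max\{f(\mathbf x):\ \mathbf x\in\mathbb N^n,\ \mathbf x\le \mathbf b,\ \|\mathbf x\|_1\le k\}\tag{MCC}$$

for monotone functions $f$ that need not be submodular. One motivating example assigns power levels to sensors. Their ratios depend on the submodularity ratio $\gamma_s$, which Das and Kempe [13] introduced to explain why greedy selection works for regression.

When $f$ is an oracle, the greedy ratio $1-e^{-\gamma_s}$ is optimal [19]. This does not settle the applications, where $f$ is given by explicit matrices. For regression with a correlation matrix $C\succeq\lambda I$, greedy selection guarantees $1-e^{-\lambda}$. Under a matroid constraint, the known guarantees are about $\lambda^2$ for small $\lambda$. An algorithm that reads $C$ could conceivably do much better.

We find the limit for all *variance-reduction functions* (Section 3). This class contains regression, Bayesian A-optimal design, and Gaussian sensing with power levels. Our contributions are the following.

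- **An optimal algorithm.** RelaxRound obtains ratio $\lambda-\varepsilon$ over any integer polymatroid, in time polynomial in the bit length of the budget. For Problem MCC it is deterministic. With budget $s$, it obtains a $\min\{1,\lambda s/k\}-\varepsilon$ fraction of the optimum for budget $k$ (Theorem 1). For regression under a cardinality constraint, a bound on sparse eigenvalues is enough (Theorem 2).
- **Matching NP-hardness.** For every fixed $\lambda$ and every fixed $s/k\ge1$, the fraction $\min\{1,\lambda s/k\}$ cannot be improved unless P = NP (Theorem 3).
- **The condition-number threshold.** Our main hardness result also controls the *largest* eigenvalue. Under ETH, the sparsity overhead needed for least squares with condition number $\kappa$ is exactly $\kappa$ (Theorem 5). This follows from a gap of $1-\varepsilon$ versus $\varepsilon$ for sparse eigenvalues (Theorem 4). Gaps of this kind were previously derived from the Small-Set Expansion Hypothesis.

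## 2 Related Work

**Weak submodularity.** The bound $\gamma_s\ge\lambda$ is due to Das and Kempe [13] for regression. Analogues hold for experimental design [9, 19]. Under a matroid constraint, Chen, Feldman and Karbasi [12] obtain $(1+1/\gamma_s)^{-2}$. Thiery and Ward [31] obtain $\lambda^2/(1+\lambda^2)$ for regression, and a ratio tending to $1-1/e$ as $\lambda\to1$. Fu et al. [16] obtain $1-(\gamma_s/(2-\gamma_s))^{\gamma_s^2/(2-2\gamma_s)}$. These algorithms need only a value oracle, whereas ours uses the matrices.

**Relaxation and rounding.** Our concave relaxation is classical in experimental design. Pilanci, Wainwright and El Ghaoui [27] used it with randomized rounding for sparse regression. Rescaling sampled coefficients to keep them unbiased is Maurey's method, as used in [30]. Maximum-entropy rounding appears in [6]. We obtain the exact constant from the log-concavity of matroid basis polynomials [3].

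**Sparse least squares.** Axiotis and Sviridenko [7] match the best $k$-sparse error with $O(\kappa k)$ variables, where $\kappa$ is a restricted condition number; see also [24]. They conjectured that $O(\kappa^{1-\alpha}k)$ variables are insufficient in polynomial time, for every $\alpha>0$. A preprint of Lin, Mirrokni and Woodruff [23], which we cite from memory, derives this from a form of the Small-Set Expansion Hypothesis. Hardness without a bound on the conditioning appears in [15]. The encoding of Label Cover by linear equations in Theorem 3 follows [4].

**Sparse eigenvalues.** Arbitrary constant gaps for restricted isometry [25] and sparse PCA [11] are known under the Small-Set Expansion Hypothesis. Smaller gaps are NP-hard [11, 32].

Theorem 4 starts from the ETH-hardness of optimization over product states [1, 18], which Barak et al. [8] used for the $2\to4$ norm. A large $2\to4$ norm is not enough here: we need an indicator vector that is almost a top eigenvector. Our construction takes the use of Gaussian halfspaces from [28]. It takes the principle that small contractions force Gaussian fourth moments from [26].

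## 3 Variance Reduction on the Lattice

**Notations.** For a matrix $W$, let $W_i$ be its $i$th row. Matrix inner products are entrywise. The indicator vector of a set $A$ is $\mathbf 1_A$, and a vector is $s$-sparse if it has at most $s$ nonzero entries. All inputs are rational. Polymatroids are integral and given by rank oracles.

**Definition 1.** Let $K\succeq0$ be $n\times n$ and let $B$ be $n\times m$. The associated *variance-reduction function* on $\mathbb R_{\ge0}^n$ is

$$f(\mathbf z)=\max_W\ \Big\{2\langle B,W\rangle-\langle W,KW\rangle-\sum_{i:z_i>0}\frac{\|W_i\|^2}{z_i}\Big\},\tag{1}$$

where $W_i=0$ is required if $z_i=0$. It has *noise share* $\lambda\in(0,1]$ if $1+K_{ii}\le1/\lambda$ for all $i$.

With $Z=\operatorname{diag}(\mathbf z)$, we have $f(\mathbf z)=\operatorname{tr}B^\top(I+ZK)^{-1}ZB$. To interpret this, let a Gaussian signal have covariance $K$ and cross-covariance $B$ with $m$ targets. Sensor $i$, run at level $z_i$, reports coordinate $i$ of the signal with independent noise of variance $1/z_i$. Then $f(\mathbf z)$ is the total target variance explained by the sensors.

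**Definition 2.** In *subset selection*, the input is a Gram matrix $C=X^\top X$ with $C_{ii}\le1$ and a vector $\mathbf c=X^\top y$. The objective is

$$R(A)=\|y\|^2-\min_{\operatorname{supp}\beta\subseteq A}\|X\beta-y\|^2=\max_{\operatorname{supp}\beta\subseteq A}\frac{(\mathbf c^\top\beta)^2}{\beta^\top C\beta}.$$

If $C\succeq\lambda I$, take $K=C/\lambda-I$ and $B=\mathbf c$. Then $f$ has noise share $\lambda$, and $f(\mathbf 1_A)=\lambda R(A)$.

Every rational $C\succeq0$ can be factored as $X^\top X$, with $X$ rational, in polynomial time. Indeed, compute an $LDL^\top$ factorization, and write each pivot $p/q=pq/q^2$ as a sum of rational squares using the binary expansion of $pq$. If $C\succ0$, every $\mathbf c$ is realized by $y=XC^{-1}\mathbf c$. Our reductions therefore specify only $C$ and $\mathbf c$.

The following proposition is proved in Appendix B.

**Proposition 1.** *Let $W$ attain (1) at $\mathbf z$, and put $r=B-KW$. Then $W_i=z_ir_i$ for all $i$, and every $\mathbf z'\ge0$ satisfies*

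$$f(\mathbf z')\le\langle W,KW\rangle+\sum_i z'_i\|r_i\|^2,\qquad\text{with equality at }\mathbf z'=\mathbf z.\tag{2}$$

*The function $f$ is monotone and concave, and $f(\theta\mathbf z)\ge\theta f(\mathbf z)$ for $\theta\in[0,1]$. Its lattice submodularity ratio is at least $\lambda$.*

## 4 Algorithms

### 4.1 The RelaxRound Algorithm

**Description.** RelaxRound maximizes the concave function (1) over real vectors. It then applies Algorithm 1, which rounds the fractional parts to a random base of a matroid. For a matroid and a real vector $\mathbf h$, let $\mu_{\mathbf h}$ give each base $A$ probability proportional to $\exp(\sum_{i\in A}h_i)$. Let $\mathbf m(\mathbf h)$ be its vector of marginals.

> **Algorithm 1: Round**$(\mathcal P,\mathbf z,\varepsilon)$, for a polymatroid $\mathcal P$ and $\mathbf z\in\mathcal P$
>
> 1. Set $\mathbf a=\lfloor\mathbf z\rfloor$ and $J=\{i:z_i\notin\mathbb N\}$.
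> 2. Let $\mathcal M$ be the matroid on $J$ in which $A$ is independent when $\mathbf a+\mathbf 1_A\in\mathcal P$.
> 3. Increase $(1-\varepsilon)(\mathbf z-\mathbf a)+\frac\varepsilon n\mathbf 1_J$ to a point $\mathbf u$ of the base polytope of $\mathcal M$.
> 4. Find $\mathbf h$ with $\|\mathbf m(\mathbf h)-\mathbf u\|_2\le\varepsilon/n$.
> 5. Sample $A\sim\mu_{\mathbf h}$ and return $\mathbf g=\mathbf a+\mathbf 1_A$.

It is standard that $\{\mathbf u\in[0,1]^J:\mathbf a+\mathbf u\in\mathcal P\}$ is the independence polytope of the matroid $\mathcal M$. This polytope contains $\mathbf z-\mathbf a$, so $\mathcal M$ has no loops. It therefore contains $\mathbf 1_J/n$, and line 3 is well defined. Lines 2 and 3 can be carried out by submodular minimization [17].

The next lemma, proved in Appendix C, handles lines 4 and 5.

**Lemma 1.** *If $A\sim\mu_{\mathbf h}$, then $\operatorname{Cov}(\mathbf 1_A)\preceq\operatorname{diag}(\mathbf m(\mathbf h))$. Lines 4 and 5 can be implemented with failure probability and total variation error $\zeta$, in time polynomial in the input length, $1/\varepsilon$ and $\log(1/\zeta)$.*

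**Performance ratios.**

**Theorem 1.** *Let $f$ have noise share $\lambda$, and let $\varepsilon\in(0,1)$. The following can be done in time polynomial in the input length and $1/\varepsilon$.*

*(a) Given a box $\mathbf b$ and budgets $k,s\ge1$, a deterministic algorithm finds $\mathbf g\in\mathbb N^n$ with $\mathbf g\le\mathbf b$, $\|\mathbf g\|_1\le s$ and*

$$f(\mathbf g)\ge(1-\varepsilon)\min\Big\{1,\frac{\lambda s}{k}\Big\}\cdot\max\{f(\mathbf z):0\le\mathbf z\le\mathbf b,\ \|\mathbf z\|_1\le k\}.$$

*(b) Given a polymatroid $\mathcal P$, a randomized algorithm finds $\mathbf g\in\mathcal P\cap\mathbb N^n$ with*

$$\mathbb E f(\mathbf g)\ge(1-\varepsilon)\max_{\mathbf z\in\mathcal P}f(\lambda\mathbf z)\ge(1-\varepsilon)\lambda\max_{\mathbf z\in\mathcal P}f(\mathbf z).$$

*Proof.* For $J\subseteq[n]$, let $\mathbf z^J$ be obtained from $\mathbf z$ by multiplying the coordinates in $J$ by $\lambda$.

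**Claim 1.** *Let $\mathbf g\ge0$ be random, with mean $\bar{\mathbf z}$ and $\operatorname{Cov}(\mathbf g)\preceq\operatorname{diag}(\bar z_i\mathbf 1[i\in J])$. Then $\mathbb Ef(\mathbf g)\ge f(\bar{\mathbf z}^J)$.*

*Proof.* Discard the coordinates with $\bar z_i=0$. Let $W$ attain (1) at $\bar{\mathbf z}^J$, and use the rows $g_iW_i/\bar z_i$ as a test matrix for $f(\mathbf g)$. This gives

$$f(\mathbf g)\ge q(\mathbf g):=\sum_i g_i\Big(\frac{2\langle B_i,W_i\rangle}{\bar z_i}-\frac{\|W_i\|^2}{\bar z_i^2}\Big)-\mathbf g^\top Q\mathbf g,\qquad Q_{ij}=\frac{K_{ij}\langle W_i,W_j\rangle}{\bar z_i\bar z_j}.$$

By the Schur product theorem, $Q\succeq0$. Hence

$$\mathbb E\,\mathbf g^\top Q\mathbf g=\langle W,KW\rangle+\langle Q,\operatorname{Cov}(\mathbf g)\rangle\le\langle W,KW\rangle+\sum_{i\in J}\frac{K_{ii}\|W_i\|^2}{\bar z_i}.$$

Since $1+K_{ii}\le1/\lambda$, it follows that $\mathbb E q(\mathbf g)\ge f(\bar{\mathbf z}^J)$. ∎

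The output of Round has mean at least $(1-\varepsilon)\mathbf z$. By Lemma 1 it satisfies the hypothesis of Claim 1, so

$$\mathbb Ef(\mathbf g)\ge(1-\varepsilon)f(\mathbf z^J).\tag{3}$$

For (b), use the ellipsoid method [17] to maximize $f(\lambda\mathbf z)$ over $\mathcal P$ within a factor $1-\varepsilon$. Relative accuracy is attainable because a nonzero optimum is at least a nonzero value $f(\lambda\mathbf e_i)$, which has polynomial bit length. Now apply (3) and $\mathbf z^J\ge\lambda\mathbf z$. With $\zeta=\varepsilon\lambda$, the errors in Lemma 1 cost a further factor $1-O(\varepsilon)$.

For (a), let $\mathbf v$ be a $(1-\varepsilon)$-optimal real vector for budget $k$. Put $z_i=\min\{b_i,sv_i/k\}$, and round $\mathbf z$ within the box with budget $s$. If $z_i=b_i$, then $i\notin J$ and $z^J_i\ge v_i$. Otherwise $z_i^J\ge\lambda sv_i/k$. Thus $\mathbf z^J\ge\min\{1,\lambda s/k\}\,\mathbf v$, and (3) gives the bound in expectation.

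In case (a), $\mathcal M$ is a uniform matroid. All marginals and pair marginals of $\mu_{\mathbf h}$, also after fixing some coordinates, can be computed from elementary symmetric polynomials by dynamic programming. So line 4 needs no sampling, and line 5 can be replaced by the method of conditional expectations for the quadratic $q$. Rescaling $\varepsilon$ finishes both parts. ∎

### 4.2 Singular Correlation Matrices

With more variables than observations, $C$ is singular and only small principal submatrices can be well conditioned. Appendix C proves two guarantees for this case.

**Theorem 2.** *Consider subset selection, and let $\varepsilon\in(0,1)$.*

*(a) Suppose that every principal submatrix of $C$ of order at most $11k/(\lambda\varepsilon^2)$ has smallest eigenvalue at least $\lambda$. Then a deterministic polynomial-time algorithm finds $A$ with $|A|\le s$ and*

$$R(A)\ge(1-2\varepsilon)\min\{1,\lambda s/k\}\max_{|O|\le k}R(O).$$

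*(b) For arbitrary $C$ and any matroid, a randomized polynomial-time algorithm finds an independent set $A$ such that, for every nonempty independent set $O$,*

$$\mathbb E R(A)\ge(1-\varepsilon)\frac{\lambda_{\min}(C_O)}{1+\lambda_{\min}(C_O)}R(O).$$

## 5 Hardness of Approximation

**Overview.** All hard instances have $\mathbf c=\mathbf 1$. In a positive instance, some $k$ columns partly cancel one another, and their value is about $k/\lambda$. In a negative instance, any $s\ge k$ columns in the relevant range are worth at most about $s$, as if they were orthogonal. For randomized algorithms, use the randomized versions of the complexity assumptions.

### 5.1 The Smallest Eigenvalue

**Theorem 3.** *Fix a rational $\lambda\in(0,1)$, $L\ge1$ and $\varepsilon>0$. For $C\succeq\lambda I$ with unit diagonal and $\mathbf c=\mathbf 1$, it is NP-hard to distinguish between:*

- *some $A$ with $|A|=k$ has $R(A)\ge k/\lambda$;*
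- *for all $s\in[k,Lk]$, every $A$ with $|A|\le s$ has $R(A)\le(1+\varepsilon)s$.*

The ratios in Theorems 1 and 2(a) are therefore optimal for fixed $s/k\ge1$. The proof is in Appendix D. Its matrices have a large top eigenvalue, so they do not give the corresponding bound in terms of the condition number. That requires a different construction.

### 5.2 A Gap for Sparse Eigenvalues

ETH implies that satisfiability of 3-CNF formulas with $N$ clauses cannot be decided in time $2^{o(N)}$ [20].

**Theorem 4.** *Fix $\varepsilon>0$ and $L\ge1$. There are $\delta>0$ and a reduction, running in time $2^{\sqrt N\operatorname{polylog}N}$, that maps a 3-CNF formula with $N$ clauses to a rational $n\times n$ matrix $0\preceq P\preceq I$. With $k=\lceil\delta n\rceil$:*

- *if the formula is satisfiable, some $A$ with $|A|=k$ has $\mathbf 1_A^\top P\mathbf 1_A\ge(1-\varepsilon)k$;*
- *otherwise, every $Lk$-sparse $\beta$ has $\beta^\top P\beta\le\varepsilon\|\beta\|^2$.*

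We use the following published result.

**Fact 1** (Aaronson et al. [1]; Harrow and Montanaro [18]; see also [8]). *For every fixed $\eta>0$, a 3-CNF formula with $N$ clauses can be mapped in time $2^{\sqrt N\operatorname{polylog}N}$ to a rational symmetric matrix $0\preceq M\preceq I$ on $\mathbb R^D\otimes\mathbb R^D$ such that:*

- *if the formula is satisfiable, some unit vector $x$ has $\langle x\otimes x,M(x\otimes x)\rangle\ge1-\eta$;*
- *otherwise, all unit vectors $u,w$ have $\langle u\otimes w,M(u\otimes w)\rangle\le\eta$.*

Here $M$ is the acceptance operator of their protocol with two unentangled proofs. The two honest proofs are equal and real: each is a tensor power of a normalized $\pm1$ vector. Taking the real part of the operator and rounding its entries gives the form stated above.

**Construction.** We choose constants in the order $\delta,T,\ell,\eta$, with $\delta,\eta$ small and $T,\ell$ large integers. None of them depends on $D$.

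Let $\Omega_0$ be a sample space of size $\operatorname{poly}(D)$ for $D$ uniform, 4-wise independent signs [21]. Put $\Omega=\Omega_0^T$ and $n=|\Omega|$. A point of $\Omega$ is a tuple $(\xi_1,\dots,\xi_T)$ of sign vectors. Norms of functions on $\Omega$ are taken with respect to the uniform probability measure; this does not affect Rayleigh quotients.

For nonempty $S\subseteq[T]$, let $\xi_S=\bigotimes_{i\in S}\xi_i$. Define

$$\Phi:\ \bigoplus_{S\ne\emptyset}(\mathbb R^D)^{\otimes S}\to L^2(\Omega),\qquad\Phi\tau=\sum_S\langle\tau_S,\xi_S\rangle.$$

The blocks $\xi_i$ are independent, with mean zero and identity covariance. Hence $\Phi$ is an isometry.

For $i<j$ in $S$, let $M_{ij}$ act as $M$ on factors $i,j$ and as the identity on the others. Let $H_S$ be the average of the $M_{ij}$ over these pairs, with $H_S=I$ when $|S|=1$. Set

$$\Pi=\bigoplus_S H_S^{\ell},\qquad P=\Phi\,\Pi^2\,\Phi^*.$$

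Then $0\preceq P\preceq I$. Its entries are $n^{-1}\sum_S\langle\xi_S,H_S^{2\ell}\xi'_S\rangle$, so they are rational and computable in polynomial time from $M$.

The idea is as follows. A good vector $x$ lets every multilinear polynomial in the forms $\langle x,\xi_i\rangle$ pass through $\Pi$, and such polynomials approximate the indicator of a small halfspace. If there is no good product vector, then $\Pi$ suppresses every tensor that splits across a cut. The polynomials that remain cannot concentrate on a small set.

**Lemma 2 (soundness).** *For each $T$, if $\ell$ is large enough, $\eta$ is small enough and the formula is unsatisfiable, then $\|\Phi\Pi\sigma\|_4\le3$ whenever $\|\sigma\|\le1$.*

*Proof.* Put $\tau=\Pi\sigma$ and $\nu=\sqrt\eta+T/\sqrt\ell$. Splitting $S$ into two nonempty parts turns $\tau_S$ into a matrix, called a *flattening*.

**Claim 2.** *Every flattening of $\tau_S$ has operator norm at most $\nu$.*

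*Proof.* Let $u,w$ be unit tensors on the two parts, and let $i<j$ lie in different parts. Let $\rho_i,\rho_j$ be the reduced density matrices of $u\otimes w$ on factors $i,j$. They are real, positive semidefinite and of trace one. The reduced matrix on the pair is $\rho_i\otimes\rho_j$, so

$$\langle u\otimes w,M_{ij}(u\otimes w)\rangle=\operatorname{tr}M(\rho_i\otimes\rho_j)\le\eta.$$

Thus $|\langle u\otimes w,M_{ij}\tau_S\rangle|\le\sqrt\eta$. Also, $(I-M_{ij})^2\preceq I-M_{ij}\preceq T^2(I-H_S)$. Therefore

$$\|(I-M_{ij})\tau_S\|^2\le T^2\max_{0\le t\le1}t^{2\ell}(1-t)\le T^2/\ell.$$

Together these bounds give $|\langle u\otimes w,\tau_S\rangle|\le\nu$. ∎

Write $\Phi\tau=p_1+p_2$, where $p_1$ contains the terms with $|S|=1$. Four-wise independence gives $\mathbb Ep_1^4\le3$.

Expand $\mathbb Ep_2^4$ over quadruples $(S_1,\dots,S_4)$, and take expectations block by block. A block that occurs in one or three of the sets makes the term zero. A block that occurs in two sets contracts the two corresponding indices. A block $\xi$ that occurs in all four contributes

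$$\mathbb E\,\xi(a)\xi(b)\xi(c)\xi(d)=[a=b][c=d]+[a=c][b=d]+[a=d][b=c]-2[a=b=c=d].$$

So $\mathbb Ep_2^4$ is a combination of $O_T(1)$ diagrams with coefficients $O_T(1)$. Each diagram has four tensors $t_1,\dots,t_4$, of order at least two and norm at most one. They are joined by ordinary edges and possibly by four-way edges. There are no loops or isolated tensors.

A diagram with only ordinary edges is the inner product of two tensors: the contraction of $t_1$ with $t_2$, and the contraction of $t_3$ with $t_4$. Its absolute value is therefore at most $\prod_a\|t_a\|$. We distinguish three cases.

1. *The diagram is disconnected.* It consists of two fully contracted pairs and has coefficient one. These diagrams sum to $3(\sum_{|S|\ge2}\|\tau_S\|^2)^2\le3$.

2. *It is connected and has only ordinary edges.* Some tensor, say $t_1$, has two different neighbors; let $t_2$ be one of them. The edges between $t_1$ and $t_2$ use a nonempty proper subset of the indices of $t_1$. By Claim 2, their contraction has norm at most $\nu$. So the diagram has absolute value at most $\nu$.

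3. *It has a four-way edge.* Fix the indices on all four-way edges to a tuple $\alpha$, and let $t_a^\alpha$ be the resulting slices. Each $t_1^\alpha$ is part of a row of a flattening, so $\|t_1^\alpha\|\le\nu$. The diagram has absolute value at most
$$\sum_\alpha\prod_{a=1}^4\|t_a^\alpha\|\le\nu\sum_\alpha\|t_2^\alpha\|\,\|t_3^\alpha\|\le\nu.$$

Hence $\mathbb Ep_2^4\le3+O_T(\nu)\le4$ when $\nu$ is small, and $\|\Phi\tau\|_4\le3^{1/4}+4^{1/4}<3$. ∎

**Lemma 3 (completeness).** *Fix $\delta\in(0,1/2)$. If $T$ is large enough, the following holds for every $D$ and every unit $x\in\mathbb R^D$. Put $y_i=\langle x,\xi_i\rangle$. There are a set $A\subseteq\Omega$ of size $\lceil\delta n\rceil$ and a real multilinear polynomial $p$ in $y_1,\dots,y_T$ with $\|\mathbf 1_A-p\|_2\le2\delta$.*

*Proof.* The $y_i$ are independent and identically distributed, with mean zero, variance one and fourth moment at most three. By the Berry–Esseen theorem, $Y=T^{-1/2}\sum_iy_i$ converges in distribution to a standard Gaussian $G$, uniformly in $D$ and $x$. All limits below have the same uniformity.

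Choose $t$ with $\Pr[G>t]=\delta$, and let $A$ consist of the $\lceil\delta n\rceil$ points with the largest values of $Y$. One of the sets $A$ and $\{Y>t\}$ contains the other, and both measures tend to $\delta$. Hence $\|\mathbf 1_A-\mathbf 1[Y>t]\|_2\to0$.

Finite combinations of the functions $e^{\mathrm i\theta G}$ are dense in Gaussian $L^2$. Fix such a combination $\phi$ with $\|\phi(G)-\mathbf 1[G>t]\|_2<\delta$. The function $|\phi-\mathbf 1_{(t,\infty)}|^2$ is bounded and has at most one discontinuity. So the same inequality holds with $Y$ in place of $G$ when $T$ is large.

It remains to approximate each $e^{\mathrm i\theta Y}$ by a multilinear polynomial. With $u=\theta/\sqrt T$, Taylor expansion gives

$$\mathbb E(1+\mathrm iuy_1)e^{-\mathrm iuy_1}=1+u^2/2+O(|u|^3).$$

By independence,

$$\Big\|\prod_j(1+\mathrm iuy_j)-e^{\theta^2/2+\mathrm i\theta Y}\Big\|_2^2=(1+u^2)^T+e^{\theta^2}-2e^{\theta^2/2}\operatorname{Re}\big(1+u^2/2+O(|u|^3)\big)^T,$$

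which tends to zero. Replace each $e^{\mathrm i\theta Y}$ in $\phi(Y)$ by $e^{-\theta^2/2}\prod_j(1+\mathrm iuy_j)$, and take the real part. ∎

*Proof of Theorem 4.* Choose $\delta$ with $64\delta\le\min\{\varepsilon,1\}$ and $9\sqrt{2L\delta}\le\varepsilon$. Choose $T$ by Lemma 3, large enough that $k/n\le2\delta$. Then choose $\ell$ and $\eta$ by Lemma 2, with $2\ell\eta\le\delta^2$ as well.

Suppose the formula is unsatisfiable, and let $\beta$ be supported on a set $A$ with $|A|\le Lk$. The measure of $A$ is at most $2L\delta$. By Hölder's inequality and Lemma 2,

$$\langle\beta,P\beta\rangle=\max_{\|\sigma\|\le1}\langle\beta,\Phi\Pi\sigma\rangle^2\le9\sqrt{2L\delta}\,\|\beta\|_2^2\le\varepsilon\|\beta\|_2^2.$$

Suppose it is satisfiable. Take $x$ from Fact 1, and take $A$ and $p$ from Lemma 3. Since $|\mathbb Ep|\le4\delta$, the polynomial $p_0=p-\mathbb Ep$ satisfies $\|\mathbf 1_A-p_0\|_2\le6\delta$ and $\|p_0\|_2\le2$. Moreover $p_0=\Phi\tau$, where each $\tau_S$ is a multiple of $x^{\otimes S}$.

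We have $\langle x^{\otimes S},H_Sx^{\otimes S}\rangle\ge1-\eta$. By Jensen's inequality, $\langle\tau,\Pi^2\tau\rangle\ge(1-\eta)^{2\ell}\|\tau\|^2$. Consequently

$$\|(I-P)^{1/2}\mathbf 1_A\|_2\le6\delta+2\sqrt{2\ell\eta}\le8\delta.$$

Since $\|\mathbf 1_A\|_2^2\ge\delta$, the Rayleigh quotient of $\mathbf 1_A$ under $P$ is at least $1-64\delta\ge1-\varepsilon$. ∎

### 5.3 The Condition Number

**Theorem 5.** *Fix a rational $\kappa>1$. Consider inputs $(X,y,k)$ in which $X^\top X$ has condition number at most $\kappa$. Let $E_k$ be the minimum of $\|X\beta-y\|^2$ over $k$-sparse $\beta$.*

*(a) A $\lceil\kappa k\rceil$-sparse $\beta$ with $\|X\beta-y\|^2\le E_k+\varepsilon\|y\|^2$ can be found deterministically, in time polynomial in the input length and $1/\varepsilon$.*

*(b) Assume ETH and let $1\le L<\kappa$. There is $\varepsilon_0>0$ such that no polynomial-time algorithm always finds an $Lk$-sparse $\beta$ with $\|X\beta-y\|^2\le E_k+\varepsilon_0\|y\|^2$. Nor can such an algorithm, using $Lk$ columns, guarantee any fixed fraction larger than $L/\kappa$ of $\max_{|A|\le k}R(A)$.*

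*Proof.* For (a), let $C=X^\top X$ and $t=\max_iC_{ii}/\kappa$. Then $C\succeq tI$. The function defined by $K=C/t-I$ and $B=X^\top y$ has noise share $1/\kappa$, and $f(\mathbf 1_A)=tR(A)$. Apply Theorem 1(a) with $\mathbf b=\mathbf 1$ and $s=\lceil\kappa k\rceil$.

For (b), take a small rational $\varepsilon$, put $\lambda=(1+\varepsilon)/\kappa<1$, and compute $P$ from Theorem 4. If some $P_{ii}>\varepsilon$, the formula is satisfiable and we are done. Otherwise let $\Delta$ be the diagonal part of $P$, and set

$$C=I-(1-\lambda)(P-\Delta),\qquad\mathbf c=\mathbf 1.\tag{4}$$

This matrix has unit diagonal and satisfies $\lambda I\preceq C\preceq(1+\varepsilon)I$. Its condition number is thus at most $\kappa$.

If the formula is satisfiable, the set $A$ from Theorem 4 has $\mathbf 1_A^\top C\mathbf 1_A\le(\lambda+2\varepsilon)k$. So $R(A)\ge k/(\lambda+2\varepsilon)$.

If it is unsatisfiable, every $Lk$-sparse $\beta$ has $\beta^\top C\beta\ge(1-\varepsilon)\|\beta\|^2$ and $(\mathbf 1^\top\beta)^2\le Lk\|\beta\|^2$. So $R(A)\le Lk/(1-\varepsilon)$ whenever $|A|\le Lk$.

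The ratio of these two bounds tends to $L/\kappa<1$ as $\varepsilon\to0$. Also $\|y\|^2=\mathbf 1^\top C^{-1}\mathbf 1\le k/(\delta\lambda)$, so for small $\varepsilon$ their difference is at least a constant fraction of $\|y\|^2$. An algorithm of either kind would decide 3-SAT in time $2^{\sqrt N\operatorname{polylog}N}$, contradicting ETH. ∎

Restricted condition numbers never exceed the full one. Taking $\kappa$ to be a large constant therefore proves the conjecture of [7] under ETH.

**Corollary 1.** *Assume ETH, and fix $\varepsilon\in(0,1/3)$ and $L\ge1$.*

*(a) Sparse PCA, the maximization of $\beta^\top P\beta$ over $k$-sparse unit vectors for $P\succeq0$, has no polynomial-time constant-factor approximation.*

*(b) For matrices $X$ with unit columns, no polynomial-time algorithm distinguishes between the following cases: every $Lk$-sparse unit vector has $\|X\beta\|^2\in[1-\varepsilon,1+\varepsilon]$; or some $k$-sparse unit vector has $\|X\beta\|^2\le2\varepsilon$.*

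*Proof.* Part (a) is immediate from Theorem 4. For (b), factor (4) with $\lambda=0$. ∎

## 6 Conclusions

For variance reduction with noise share $\lambda$, budget $s\ge k$ buys exactly a $\min\{1,\lambda s/k\}$ fraction of the optimum for budget $k$ in polynomial time, unless P = NP. When $s=k$, replacing the cardinality constraint by a polymatroid costs nothing. Under ETH, bounding the largest eigenvalue does not improve the trade-off.

Two questions remain. We do not know whether Theorems 4 and 5(b) have analogues assuming only P ≠ NP. We also do not know whether Theorem 2(a) holds when the eigenvalue bound is assumed only for submatrices of order $k+s$.

## A Organization of the Appendix

Appendix B proves Proposition 1. Appendix C proves Lemma 1 and Theorem 2. Appendix D proves Theorem 3.

## B Proofs for Section 3

*Proof of Proposition 1.* First-order optimality in (1) gives $W_i=z_ir_i$. For any $V$, the inequality $\langle V-W,K(V-W)\rangle\ge0$ implies

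$$2\langle B,V\rangle-\langle V,KV\rangle\le\langle W,KW\rangle+2\langle r,V\rangle.$$

Also $2\langle r_i,V_i\rangle-\|V_i\|^2/z_i'\le z_i'\|r_i\|^2$. Both are equalities when $V=W$ and $\mathbf z'=\mathbf z$, which proves (2).

Thus $f$ is a minimum of nondecreasing affine functions, so it is monotone and concave. Since $f(\mathbf 0)=0$, concavity gives $f(\theta\mathbf z)\ge\theta f(\mathbf z)$.

To bound $f(\mathbf z+\mathbf e_i)$, add $\lambda r_i$ to row $i$ of $W$. Since $(z_i+\lambda)^2/(z_i+1)\le z_i+\lambda^2$,

$$f(\mathbf z+\mathbf e_i)-f(\mathbf z)\ge\big(2\lambda-\lambda^2(1+K_{ii})\big)\|r_i\|^2\ge\lambda\|r_i\|^2.$$

For $\mathbf z'\ge\mathbf z$, combining this with (2) gives

$$\sum_i(z_i'-z_i)\big(f(\mathbf z+\mathbf e_i)-f(\mathbf z)\big)\ge\lambda\big(f(\mathbf z')-f(\mathbf z)\big).$$

This is the inequality that defines the lattice submodularity ratio in [22]. ∎

## C Proofs for Section 4

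*Proof of Lemma 1.* We use two results about an arbitrary matroid.

- The polynomial $G(\mathbf t)=\sum_{A\text{ base}}\prod_{i\in A}t_i$ is log-concave on the positive orthant [3].
- The distribution $\mu_{\mathbf h}$ can be sampled within total variation $\zeta$, in time polynomial in $n$, the bit length of the weights and $\log(1/\zeta)$ [2].

At $t_i=e^{h_i}$, the matrix $(t_it_j\,\partial_i\partial_j\ln G)$ equals $\operatorname{Cov}(\mathbf 1_A)-\operatorname{diag}(\mathbf m(\mathbf h))$. Log-concavity gives the covariance bound.

For line 4, consider $\Psi(\mathbf h)=\ln G(e^{\mathbf h})-\langle\mathbf h,\mathbf u\rangle$. It is nonnegative because $\mathbf u$ is a convex combination of bases. Moreover $\Psi(\mathbf 0)\le n$, $\nabla\Psi=\mathbf m(\mathbf h)-\mathbf u$, and $0\preceq\nabla^2\Psi\preceq I$.

Put $\alpha=\varepsilon/n$ and start at $\mathbf h=\mathbf 0$. Estimate the gradient by sampling, obtaining $\mathbf d$ with Euclidean error at most $\alpha/8$. If $\|\mathbf d\|\le\alpha/2$, stop. Otherwise replace $\mathbf h$ by $\mathbf h-\mathbf d$. This lowers $\Psi$ by at least

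$$\|\mathbf d\|\big(\|\mathbf d\|/2-\alpha/8\big)\ge\alpha^2/16.$$

So there are at most $16n/\alpha^2$ updates, and $\|\mathbf h\|$ stays polynomially bounded. The weights $e^{h_i}$ can therefore be replaced by close rational approximations of polynomial length. Hoeffding's inequality bounds the number of samples needed. ∎

*Proof of Theorem 2(a).* Put $K=C/\lambda-I$, $B=\mathbf c$ and $\rho=1/\lambda-1$, so that $K_{ii}\le\rho$. Formula (1) and Proposition 1 apply on every set of at most $11k/(\lambda\varepsilon^2)$ coordinates.

We may assume $k\le n$. Let $O$ be an optimal set of size $k$, and let $\mathrm{OPT}=f(\mathbf 1_O)>0$. For a set $U$ of coordinates, define

$$F(U)=\max\{f(\mathbf z):\mathbf z\in[0,1]^U,\ \|\mathbf z\|_1\le k\}.$$

**Claim 3.** *If $|U|+k\le11k/(\lambda\varepsilon^2)$ and $F(U)\le(1-\varepsilon)\mathrm{OPT}$, then some $i$ has*

$$F(U\cup\{i\})\ge F(U)+\frac{\lambda\varepsilon^2}{8k}\mathrm{OPT}.$$

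*Proof.* Let $\mathbf z$ attain $F(U)$, and take $W,r$ as in Proposition 1. Put $a_i=1-z_i$ for $i\in O$, and

$$p=\sum_{i\in O}a_ir_i^2,\qquad q=\sum_{j\notin O}z_jr_j^2.$$

By (2) on $U\cup O$, we have $p-q\ge\varepsilon\,\mathrm{OPT}$ and $q\le f(\mathbf z)\le\mathrm{OPT}$.

Let $t=\lambda\varepsilon/4$ and $t_i=ta_i/\sum_{j\in O}a_j$. For $i\in O$, form $\mathbf z^i$ by adding $ta_i$ to $z_i$ and multiplying the coordinates outside $O$ by $1-t_i$. This vector is feasible, because $\sum_{j\notin O}z_j\le\sum_{j\in O}a_j$.

Using the test vector $W+ta_ir_i\mathbf e_i$ in (1) gives

$$f(\mathbf z^i)-f(\mathbf z)\ge ta_ir_i^2(1-\rho t)-\frac{t_i\,q}{1-t}.$$

Since $1/(1-t)\le1+2t$, the sum over $i\in O$ is at least

$$t\big[(1-\rho t)p-(1+2t)q\big]\ge t\,(\varepsilon-2t/\lambda)\,\mathrm{OPT}=\lambda\varepsilon^2\,\mathrm{OPT}/8.\qquad∎$$

Start with $U=\emptyset$. For $\lceil9k/(\lambda\varepsilon^2)\rceil$ steps, or until $U=[n]$, add the coordinate that maximizes $F(U\cup\{i\})$. Compute these values within additive error $\lambda\varepsilon^2\max_if(\mathbf e_i)/(144k)$.

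By Claim 3, each step gains at least $\lambda\varepsilon^2\mathrm{OPT}/(9k)$ until $F(U)\ge(1-\varepsilon)\mathrm{OPT}$. So this bound holds at the end. Apply Theorem 1(a) to the columns in $U$. ∎

*Proof of Theorem 2(b).* For $t=\varepsilon/2$, take $K=C/t$ and $B=\mathbf c$. This function has noise share $\lambda=t/(1+t)$, and

$$f(\mathbf 1_A)=t\,\mathbf c_A^\top(C_A+tI)^{-1}\mathbf c_A\le tR(A).$$

With $\mu=\lambda_{\min}(C_O)$,

$$f(\lambda\mathbf 1_O)=t\,\mathbf c_O^\top\big(C_O+(1+t)I\big)^{-1}\mathbf c_O\ge\frac{t\mu}{1+t+\mu}R(O).$$

Apply the first inequality of Theorem 1(b), with accuracy $\varepsilon/2$. ∎

## D Proofs for Section 5

*Proof of Theorem 3.* A Label Cover instance is a biregular bipartite graph. Each edge $e=(v,w)$ carries a map $\pi_e$ from the labels of $v$ to the labels of $w$, and is satisfied when $\pi_e$ sends the chosen label of $v$ to that of $w$. For every $\zeta>0$, it is NP-hard to distinguish satisfiable instances from those in which no labeling satisfies more than a $\zeta$ fraction of the edges [5, 10, 14, 29].

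We may assume that both sides have the same degree $d$. To arrange this, replace each vertex by as many copies as its degree, and each edge by a complete bipartite graph. The optimal fraction of satisfied edges is unchanged.

Let $k$ be the number of vertices. There is one coordinate $\beta_{v,a}$ for each vertex $v$ and label $a$. Put $m_v=\sum_a\beta_{v,a}$ and $\Sigma=\sum_vm_v$. Define

$$q_e=\sum_{a'}\Big(\sum_{a:\pi_e(a)=a'}\beta_{v,a}-\beta_{w,a'}\Big)^2,\qquad Q_1=\frac1d\sum_eq_e,\qquad Q_2=\frac k{k-1}\sum_v\Big(m_v-\frac\Sigma k\Big)^2.$$

The quadratic forms $Q_1$ and $Q_2$ are positive semidefinite and have unit diagonal. For a small rational $\eta>0$, let $Q=(1-\eta)Q_1+\eta Q_2$, and define $C$ by

$$\beta^\top C\beta=\lambda\|\beta\|^2+(1-\lambda)Q.$$

If the instance is satisfiable, the indicator of a satisfying labeling has $Q=0$. Its support therefore has value at least $k/\lambda$.

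In the other case, let $\beta$ be supported on $A$, where $|A|\le s$ and $k\le s\le Lk$. Let $A_v$ be the set of labels of $v$ that occur in $A$. Call an edge $e=(v,w)$ *bad* if $\pi_e(A_v)\cap A_w\ne\emptyset$, and let $\mu$ be the fraction of bad edges.

For any $\Lambda\ge1$, at most a $2L/\Lambda$ fraction of the edges touch a vertex with $|A_v|>\Lambda$. Choosing a uniformly random label from each nonempty $A_v$ satisfies every other bad edge with probability at least $\Lambda^{-2}$. Hence $\mu\le2L/\Lambda+\Lambda^2\zeta$. Choose $\Lambda$ and then $\zeta$ so that $\mu\le\eta^2$.

On an edge that is not bad, no term of $q_e$ involves both $A_v$ and $A_w$. By Cauchy–Schwarz,

$$|m_v+m_w|\le\sqrt{(|A_v|+|A_w|)\,q_e}.$$

Let $t_v\in[0,1]$ be the fraction of bad edges at $v$, so that $\sum_vt_v=\mu k$. Then

$$(1-\mu)\Sigma=\frac1d\sum_{(v,w)\text{ not bad}}(m_v+m_w)+\sum_vt_v\Big(m_v-\frac\Sigma k\Big).$$

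The right side has absolute value at most $\sqrt{sQ_1}+\sqrt{\mu kQ_2}$. A final use of Cauchy–Schwarz gives

$$\Sigma^2\le\frac{s}{(1-\eta^2)^2}\Big(\frac1{1-\eta}+\eta\Big)Q\le(1+\varepsilon)\,s\,Q$$

when $\eta$ is small. We also have $\Sigma^2\le s\|\beta\|^2$. Averaging these two bounds with weights $1-\lambda$ and $\lambda$ gives $\Sigma^2\le(1+\varepsilon)s\,\beta^\top C\beta$. Hence $R(A)\le(1+\varepsilon)s$. ∎
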